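\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\lo}{{\mathfrak l}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dlog}{d\log}

\title{Linear Independence of Periods Associated to Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
A connected graph $\Gamma$ has a Kirchhoff polynomial $\Psi_\Gamma=\sum_T\prod_{e\notin T}A_e$, where $T$ runs over the spanning trees. The convergent massless Feynman integrals attached to $\Gamma$ are the absolutely convergent projective integrals
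\begin{equation}\label{per}
\int_{A_e\ge0}\frac{P(A)\,\Omega}{\Psi_\Gamma^m},\qquad P\in\Q[A],
\end{equation}
with $\Omega$ the standard volume form \cite{BEK,Br1}. We call them the periods of $\Gamma$. After the computations of Broadhurst and Kreimer \cite{BK} they were expected to be combinations of multiple zeta values. Brown \cite{Br1} proved this for infinite families of graphs, with the weight bounded by the number of edges.

The geometry does not support this expectation in general. Graph hypersurfaces need not be mixed Tate \cite{BB}, even in $\phi^4$ theory \cite{BS1,BD}, although Bloch \cite{Bl} found that the sum of their classes over simple graphs with a given number of vertices is Tate. One seven-loop period has been expressed through sixth roots of unity \cite{PS}. But to conclude from such results that some real number \eqref{per} is not a multiple zeta value, one has had to assume a transcendence conjecture.

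Let $\sP_E\subset\R$ be the $\Q$-span of the periods of graphs with at most $E$ edges. The best lower bound for its dimension that I know from the literature has order $\sqrt{E/\log E}$. It comes from the zig-zag theorem \cite{BS2} and Fischler's theorem on odd zeta values \cite{Fi}. We prove, with no hypothesis,

\begin{thm}\label{main}
$\lim_{E\to\infty}(\dim_\Q\sP_E)^{1/E}=\infty$.
\end{thm}

Multiple zeta values of weight $\le w$ span a space of dimension at most $2^w$, and there is a similar exponential bound at roots of unity of any fixed order. With lemma \ref{incl} below, this gives

\begin{cor}
Fix $C>0$, an integer $M\ge1$ and a number field. For every large $\ell$, some primitive $\phi^4$ graph with at most $\ell$ loops has a period \eqref{per} which is not a linear combination, over that field, of multiple polylogarithms at $M$-th roots of unity of weight $\le C\ell$, multiplied by powers $\pi^j$ with $|j|\le C\ell$. In particular it is not a combination of multiple zeta values of weight $\le C\ell$.
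\end{cor}

The theorem holds already for convergent integrals in four space-time dimensions (theorem \ref{main4}). Numerators are essential to the proof. I do not know how to treat the integrals $\int\Omega/\Psi_\Gamma^2$ alone, nor how to exclude multiple zeta values whose weight grows faster than linearly. The proof does not exhibit a particular graph.

The idea is as follows. We consider Feynman integrals $F$ depending on a fixed number of points, whose squared norms lie in $\sP_E$. If $\sP_E$ were small, these norms could have only few orders of magnitude. On the other hand, certain discontinuities of our functions are constants, which are shown to be very evenly distributed. Together these two facts produce more independent functions than a space of analytic functions can hold.

Several ingredients are borrowed. Gram determinants of periods are used for irrationality in \cite{Zu,Br4,FLSZ}, and the zero estimate in section \ref{S6} follows Shidlovskii's method as in \cite{Fi}. Section \ref{S3} rests on dimensional reduction \cite{PaS,BI}; Portner \cite{Po} has related other planar integrals to graph periods. The integration procedure of section \ref{S4} is that of \cite{Br2,Te}, with attention to denominators. Functions with an apparent pole along $x=\bar x$ were studied by Schnetz \cite{Sc2}.

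\section{Basic Definitions}
Put $d_{ij}=|x_i-x_j|^2$, where $x_0=0$ and $x_1$ is a unit vector. Let $\sP^4_E$ be the $\Q$-span of the absolutely convergent integrals
\begin{equation}\label{pos}
\pi^{-2V}\int_{(\R^4)^V}\frac{P(d_{ij})}{\prod_{ij\in\Gamma}d_{ij}^{\nu_{ij}}}\,d^4x_2\cdots d^4x_{V+1}.
\end{equation}
Here $P$ is a polynomial over $\Q$, the $\nu_{ij}$ are positive integers, and $\Gamma$ is a graph with at most $E$ edges, one of which is $01$.

\begin{lem}\label{incl}
(i) $\sP^4_E\subset\sP_E$.\newline
(ii) A period of a graph with $E$ edges is a period of a primitive $\phi^4$ graph with fewer than $7E$ loops.
\end{lem}
\begin{proof}
(i) Use powers of $d_{01}$ to make the integrand homogeneous of degree $-2(V+1)$, and write each $d_e^{-\nu}$ as a Laplace integral in a variable $\alpha_e$. The integral over $(\alpha,x_1,\dots,x_{V+1})$ modulo scaling converges absolutely. Fixing the scale by $d_{01}=1$ gives \eqref{pos}. Fixing it by $\sum\alpha_e=1$ and doing the Gaussian integral gives a rational form whose denominator is a power of $\sum_T\prod_{e\in T}\alpha_e$. Put $A_e=1/\alpha_e$. A convergent form has no pole along $A_e=0$, so we get \eqref{per}.

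(ii) Periods of a minor are periods of the graph \cite{Br1}. Indeed, the integrals over $A_e>0$ of $mA_e^{m-1}\Psi_{\Gamma/e}\Psi_\Gamma^{-m-1}$ and $m\Psi_{\Gamma-e}\Psi_\Gamma^{-m-1}$ are $\Psi_{\Gamma-e}^{-m}$ and $\Psi_{\Gamma/e}^{-m}$. Removing a vertex from a $4$-regular graph gives a primitive $\phi^4$ graph provided every edge cut not isolating a vertex has at least six edges \cite{Sc1}. The graph on $\Z/(6E+1)$ with edges $\{i,i+1\}$ and $\{i,i+2\}$ has this property. The property survives the operation of subdividing two disjoint edges and identifying the two new vertices, as one sees by undoing the operation in a given cut. Assign to the vertices $x$ of $\Gamma$ disjoint arcs of $3\deg x$ consecutive vertices, and to the half-edges at $x$ disjoint chords $\{i,i+2\}$ in the arc of $x$. Apply the operation to the two chords of each edge, and remove the one unused vertex. The result has $\Gamma$ as a minor.
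\end{proof}

Throughout, $\lo$ denotes some power of $1+\sum|\log d_{ij}|$, summed over the points present. For three points with squared distances $d_1,d_2,d_3$ put
\[
X=\frac1{\pi^2}\int_{\R^4}\frac{d^4y}{\prod_i|y-x_i|^2},\qquad G=\sum d_e^2-2\sum_{e<f}d_ed_f,\qquad B=G^2X^5.
\]
By Feynman's parametrization, $X$ is holomorphic for $\operatorname{Re}d_e>0$, homogeneous of degree $-1$, and $O(\lo/\max d_e)$. For the triple $0,1,x$ in $\C$ it is classical that $G=(x-\bar x)^2$ and $X=D(x)/(x-\bar x)$, where $D$ is $4i$ times the Bloch--Wigner dilogarithm. Hence
\begin{equation}\label{B}
B(x)=D(x)^5/(x-\bar x).
\end{equation}
Differentiating $D$ gives
\begin{equation}\label{dX}
G\,d_e\,\partial X/\partial d_e=P_eX+\sum_fP_{ef}\log(d_e/d_f),
\end{equation}
with $P_e$ and $P_{ef}$ homogeneous polynomials of degrees $2$ and $1$.

Fix $N\ge3$, and put $K=N-1$ and $\F=\Q(\mu_N)$. Consider finitely many points $x_i\in\C$, divided into {\it terminals}, among which are $x_0=0$ and $x_1=1$, and {\it internal} points. Let $\delta$ be the ratio of the least to the greatest distance between terminals.

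A {\it planar integrand} is an $\F$-linear combination of terms of the following kind: a Laurent monomial in the $x_i-x_j$ and $\bar x_i-\bar x_j$, times some factors $\log d_{ij}$, times some factors $B$ of triples containing $0$. The {\it majorant} of a term is the absolute value of the monomial, times $1/\max d_e$ for each $B$, times $\lo$. The integrand is {\it tame} if the integrals of these majorants over the internal points are bounded by a power of $1/\delta$, whatever the power in $\lo$. Its integral over the internal points, with measure $d^2x/\pi$ for each, is then a {\it planar integral}. The {\it size} is the largest total number of points, logarithms, factors $B$ and pairs in the denominator that occurs in a term.

\begin{lem}\label{anal}
A planar integral is real analytic in distinct terminals. It extends holomorphically to the points $(x_j+\xi_j,\bar x_j+\xi_j')$ such that $\xi,\xi'$ vanish at $0,1$ and $|\xi_i-\xi_j|,|\xi'_i-\xi'_j|\le\ve|x_i-x_j|$. Here $\ve>0$ depends only on the number of terminals.
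\end{lem}
\begin{proof}
Extend $\xi,\xi'$, by a linear extension operator, to functions on $\C$ with Lipschitz constants $O(\ve)$. Substitute $x+\xi(x)$ for $x$ and $\bar x+\xi'(x)$ for $\bar x$ at all points, including in the measure. Every difference is multiplied by $1+O(\ve)$. So the new integrand is holomorphic in the displacements and is dominated by a multiple of the majorant. When $\xi'=\bar\xi$ the substitution is a change of variables.
\end{proof}

\section{Dimensional Reduction}\label{S3}
Let $W_0$ be the product of the squared sines of all angles of all triangles of terminals. It is a Laurent polynomial in the $d_{ij}$. In any Euclidean space $0\le W_0\le4\delta^2$.

\begin{prop}\label{red}
Let $F$ be a planar integral with $T$ terminals besides $0,1$. Let $\Pi$ be a Laurent monomial of degree $\le n$ in the differences of terminals and their conjugates. If $m\ge Cn+m_0$, then
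\[
\pi^{-T}\int_{\C^T}W_0^m\,\Pi F\in\F\cdot\sP^4_E,\qquad E\le C\cdot\operatorname{size}(F).
\]
Here $C$ depends only on $T$, and $m_0$ only on the integrand of $F$.
\end{prop}
\begin{proof}
Treat one term of the total integrand, and make it homogeneous with powers of $x_1$ and $\bar x_1$. By reflection we may replace its monomial by the real part. Write $x_e$ for the difference vector of a pair $e$. The real part is a multihomogeneous polynomial in the scalar products $x_e\cdot x_f$, divided by a monomial in the $d_e$. So the term becomes a function $I$ of the $d_{ij}$, smooth for $d_{ij}>0$, which obeys the same majorant in $\R^4$.

Attach Grassmann variables $\psi_i,\bar\psi_i$ to each point other than $0$. For a function $I$ of the $d_{ij}$, let $\tilde I$ be the top coefficient of $I(d_{ij}+\psi_{ij}\bar\psi_{ij})$, where $\psi_{ij}=\psi_i-\psi_j$. If $I=\exp(-\sum\alpha_ed_e)$, then $\tilde I/I$ is, up to sign, the determinant of the reduced Laplacian. Gaussian integration then gives
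\begin{equation}\label{PS}
\pi^{-V}\int_{(\R^2)^V}I=\pm\,\pi^{-2V}\int_{(\R^4)^V}\tilde I.
\end{equation}
By Fourier inversion, \eqref{PS} holds for all smooth $I$ with compact support in $\{d_{ij}>0\}$.

We estimate $\tilde I$ for our term. A triple carries only two independent pairs of Grassmann differences, so each $B$ is differentiated at most twice. By \eqref{dX}, the derivatives of $B$ of order $\le2$ in the $\log d_e$ are sums of terms $X^j\cdot(\text{logarithms})\cdot(\text{a form of degree }j-1)$. No $G$ appears in a denominator, and each term is $O(\lo/\max d_e)$.

Take a minimal spanning tree $\tau$ of the configuration, and write $\psi_e=|x_e|\psi_e'$ for $e\in\tau$. For any pair $f$, the tree edges on the path joining its ends are no longer than $|x_f|$. So $\psi_f$ is $|x_f|$ times a bounded combination of the $\psi'_e$. It follows that $\tilde I$ is a sum of rational functions times products of $X$'s and logarithms, each bounded by
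\[
\text{const}\cdot\delta^{2(m-T-1)}\cdot|\Pi|\cdot(\text{majorant})\Big/\prod_{e\in\tau}d_e .
\]
Each $|x_f|$ is comparable to the longest tree edge on its path, so this bound is comparable to a function of the lengths of the tree edges. In the plane the same comparisons hold for a set of directions of the tree edges whose measure is bounded below. Moreover, the radial measure in $\R^4$ is $\prod_{e\in\tau}d_e$ times that in $\R^2$. Tameness therefore makes the bound integrable in $\R^4$ once $m\ge Cn+m_0$.

Smooth cutoffs in the $\log d_e$ obey the same estimates. By dominated convergence, \eqref{PS} holds for $I\chi(d_{01})$ with $\chi\in C_c^\infty(0,\infty)$. By homogeneity the term containing $\chi'$ is a multiple of $\int\chi'=0$, and we obtain \eqref{PS} with $x_1$ a fixed unit vector.

Finally insert the integral defining $X$, and write the logarithms as sums of
\[
\log\frac{d_{il}}{d_{ij}}=\frac1{\pi^2}\int_{\R^4}\frac{|y-x_l|^2-|y-x_j|^2}{|y-x_i|^2|y-x_j|^2|y-x_l|^2}\,d^4y .
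\]
The integral of the absolute value here is $O(\lo)$. We obtain convergent integrals \eqref{pos}, with boundedly many edges for each unit of size.
\end{proof}

\section{Polylogarithms and Denominators}\label{S4}
Write each variable point as $x=\rho u$, $\bar x=\rho/u$, and let $y_1,y_2,\dots$ be the $\rho$'s and $u$'s. A {\it letter} is a coordinate $y_j$ or a binomial $1-\zeta y^\alpha$, with $\zeta$ a root of unity and $\alpha$ a rational vector. Up to monomials, $x_i-x_j$ and $x_i\bar x_j-\bar x_ix_j$ are letters. A {\it cell} is an open convex polyhedron in the coordinates $\log\rho,\arg u$, cut out by conditions $\rho^\alpha=1$ and $u^\alpha=\zeta$. Given finitely many letters, the real domain is, up to a null set, a finite union of cells on which no letter vanishes.

A {\it polylogarithm of length $\le\ell$} on such a cell is a component of a solution of
\[
dY=\Big(\sum_lA_l\,\dlog l\Big)Y .
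\]
Here $l$ runs over the letters, and the $A_l$ are rational matrices strictly lowering a filtration with $\ell+1$ steps. Polylogarithms form a $\C$-algebra. They continue along all paths avoiding the letters, and have unipotent monodromy on a finite cover where the $y^\alpha$ are defined. Near a normal crossing boundary of that cover they are polynomials of degree $\le\ell$ in the logarithms of the boundary coordinates, with holomorphic coefficients.

Let $\sE_\ell$ be the space of finite sums $\sum R_jY_j$, where the $Y_j$ are polylogarithms of length $\le\ell$ and the $R_j$ are Laurent polynomials in the letters with algebraic coefficients.

\begin{lem}\label{int}
Fix the letters, a cell, and a set of coordinates to be integrated. There are a constant $C$, and letters and cells in the remaining coordinates, all independent of $\ell$, with the following properties.

(i) If $U\in\sE_\ell$ is integrable, its integral lies in $\sE_{\ell+C}$ on each new cell. A convergent integral of a polylogarithm against a linear combination of wedge products of forms $\dlog l$ is a polylogarithm.

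(ii) Suppose all coordinates are integrated, and put $h=C(\ell+1)^C$. Given finitely many $U\in\sE_\ell$, there are a finitely generated group $\Lambda\subset\C$ with a basis, and for large $n$ positive integers $D_n\le e^{hn}$, such that the following holds. Let $P$ be a Laurent polynomial in the letters of degree $\le n$, with integer coefficients whose absolute values sum to $|P|$. If $PU$ is integrable, then $D_n\int PU$ lies in $\Lambda$ and has coordinates at most $|P|e^{hn}$.
\end{lem}
\begin{proof}
We integrate one coordinate $y$ at a time. Subdivide the cell and replace $y$ by a root of itself. Then the letters involving $y$ factor into terms $y-\sigma_i$, where $\sigma_0=0$ and the other $\sigma_i$ are roots of unity times monomials in the remaining coordinates. The variable $y$ runs between two of the points $\sigma_i,\infty$. Adjoin the letters occurring in the $\sigma_i-\sigma_j$, and subdivide again.

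At an endpoint, $Y=\sum Y_{a,j}(y-\sigma_i)^a\log^j(y-\sigma_i)$; at $\infty$ use $1/y$. The constant term $Y_{0,0}$ solves the system obtained by dropping the letter $y-\sigma_i$ and putting $y=\sigma_i$ in the others. The other $Y_{a,j}$ are obtained from it by at most $\ell$ rounds of expanding the $1/(y-\sigma_j)$ and integrating termwise. Let $Z_i$ be the primitive of $Y\,dy/(y-\sigma_i)$ whose constant term at the lower endpoint is zero. We have
\[
\dlog(y-\sigma_i)\wedge\dlog(y-\sigma_j)=\dlog\frac{y-\sigma_i}{y-\sigma_j}\wedge\dlog(\sigma_i-\sigma_j).
\]
This identity shows that $Y$, its constant term at the lower endpoint and the $Z_i$ together solve a system of length $\le\ell+1$.

Partial fractions and integration by parts express a primitive of $RY\,dy$ through $Y$ and the $Z_i$. Each integration by parts leaves a term of smaller length, so there are at most $\ell+1$ rounds. A convergent integral is the difference of the constant terms of the primitive at the endpoints. This proves the first part of (i). For the second, the same identity writes the form as a sum of terms $\dlog(y-\sigma_i)\wedge\omega$ with $\omega$ logarithmic on the base, so only constant terms of the $Z_i$ occur.

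For (ii), suppose the degrees and pole orders entering a step are $\le n$. There are $O(\ell+1)$ rounds. Each raises the degrees and pole orders in the remaining letters by $O(n)$, and multiplies the coefficients and their conjugates by $e^{O(n)}$. Each needs a common denominator $c^n\operatorname{lcm}(1,\dots,O(n))=e^{O(n)}$. The $A_l$ enter $O(\ell+1)$ times, so they contribute a factor independent of $n$. Thus a step multiplies $n$ by $O(\ell+1)$, and the number of steps is fixed. The polylogarithms which occur, and the number field of the coefficients, do not depend on $P$ or $n$. Their final values generate $\Lambda$ over the integers of that field.
\end{proof}

For a word $w=\alpha_1\cdots\alpha_j$ in points of $\C$, put
\[
L_w(p,z)=\int_{p<t_1<\dots<t_j<z}\prod_i\frac{dt_i}{t_i-\alpha_i}.
\]
Its single-valued version \cite{Br3} is
\begin{equation}\label{sv}
\sL_w(p,z)=\int_{\C^j}\frac{\bar z-\bar p}{(\bar t_1-\bar p)(\bar t_2-\bar t_1)\cdots(\bar z-\bar t_j)}\prod_i\frac{d^2t_i}{\pi(t_i-\alpha_i)}.
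\end{equation}
It satisfies $\partial_z\sL_{w\alpha}=\sL_w/(z-\alpha)$, and vanishes at $z=p$ if $j\ge1$. So it is real analytic near $z=p$, and its restriction to $\bar z=\bar p$ is $L_w$. We use the following known fact \cite{DD,VZ}. As a function of all the points $p,z,\alpha_i$, $\sL_w$ is a linear combination of products of iterated integrals, of total length $\le j$, in the logarithmic differentials of their differences and the conjugates of these. It is therefore a polylogarithm of length $\le j$. Its letters depend only on the set of points used, and not on $j$.

\section{Roots of Unity}\label{S5}
\begin{lem}\label{gad}
There are a nonconstant polylogarithm $\Phi$, real analytic on $\C-\{0,1\}$, and planar integrals $b_\zeta(a)$ for $\zeta\in\mu_N-\{1\}$, such that
\begin{equation}\label{cau}
C_\zeta(p,\bar p):=\frac1\pi\int\frac{b_\zeta(a)\,d^2a}{a-p}=\frac{\Phi(p)-\Phi(\zeta)}{p-\zeta}.
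\end{equation}
The integrals of the majorants of $b_\zeta$ are $O(\lo\,(1+|a|)^{-3})$.
\end{lem}
\begin{proof}
Take internal points $z_1,\dots,z_N,w_1,\dots,w_{N-1}$, and put $w_0=w_N=1$. Let $m_1,\dots,m_{4N-1}$ be the monomials
\[
\frac{z_j}a,\quad\frac{\bar w_j}{\bar z_j},\quad\frac{\bar z_jw_{j-1}}{z_j\bar w_{j-1}}\quad(1\le j\le N);\qquad\frac1{w_j}\quad(1\le j<N).
\]
Their product is $a^{-N}$. For fixed $a$, any $4N-2$ of them are coordinates on the torus of the $z_j,\bar z_j,w_j,\bar w_j$. Let $d\mu$ be the product of the measures $d^2x/\pi|x|^2$ over the internal points. From $1-a^{-N}=\sum_em_1\cdots m_{e-1}(1-m_e)$ we see that
\[
\omega=(1-a^{-N})\,d\mu\Big/\prod_e(1-m_e)
\]
is a linear combination of wedge products of the $\dlog m_e$ and $\dlog(1-m_e)$. Put
\[
\Phi_0(a)=D(a)^{5N+5}\int\Theta\,\prod_{j\le N}D(z_j/w_{j-1})^5D(z_j)^5\prod_{j<N}D(w_j)^5\ \omega,
\]
where $\Theta$ is a monomial in the logarithms of the squared distances from the internal points to $0,1,a$.

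By \eqref{B}, $D(x)^5=(x-\bar x)B(x)$ and $D(x)^5/(1-\bar x/x)=xB(x)$. So the integrand is planar, and both these expressions have majorant $O(\lo\min(|x|,|x|^{-1}))$. The remaining singularities are simple poles at $z_j=a$, $z_j=w_j$ and $w_j=1$. Integrating first over the $w_j$ and then over the $z_j$, we find that the integral of the majorant is $O(\lo)$, apart from the factor $D(a)^{5N+5}(1-a^{-N})$.

For nonreal $a$ the logarithms allowed in $\Theta$ separate points, and the integrand with $\Theta=1$ is nonzero and has exponential moments in them. Hence not all its moments vanish, and we can choose $\Theta$ with $\Phi_0\ne0$. By lemma \ref{int}(i), $\Phi_0$ is a polylogarithm.

Put $b_\zeta=\Phi_0/((a-\zeta)\bar a)$. This is a planar integral because $(1-a^{-N})/(a-\zeta)$ is a Laurent polynomial in $a$, and its majorant is as stated. Put
\[
\Phi(p)=\frac1\pi\int\frac{\Phi_0(a)\,d^2a}{\bar a\,(a-p)}.
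\]
This is a polylogarithm by lemma \ref{int}(i). It is nonconstant and real analytic since $\partial_{\bar p}\Phi=-\Phi_0/\bar p$. Partial fractions give \eqref{cau}.
\end{proof}

Let $v$ be a word of length $\le2k$ in the elements of $\mu_N-\{1\}$. Take one internal point $a_\zeta$ for each such $\zeta$, and let $w(a)$ be the word $0v1$ with every $\zeta$ replaced by $a_\zeta$. Define
\begin{align*}
f(p,z)&=\int\sL_{w(a)}(p,z)\prod_\zeta\frac{\zeta-p}{a_\zeta-p}\,b_\zeta(a_\zeta)\frac{d^2a_\zeta}\pi,\\
g(p,z)&=\int f(p,t)\,\log^J\Big|\frac{z-p}{t-p}\Big|^2\,\frac{z-p}{z-t}\,\frac{d^2t}{\pi|t-p|^2},\\
\varphi_v(p,z,q)&=\int g(t,z)\,\frac{p}{t(t-p)(\bar t-\bar q)}\,\frac{d^2t}\pi .
\end{align*}
However long $v$ is, only the $K$ points $a_\zeta$ carry the functions $b_\zeta$. Apart from the $t_i$ of \eqref{sv}, the number of points is independent of $k$. By lemma \ref{int}(i), $f\in\sE_J$ for some $J=2k+O_N(1)$, and this is the $J$ we use in $g$. Likewise $\varphi_v\in\sE_{4k+O_N(1)}$. The letters and cells are independent of $k$.

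These are planar integrals of size $O(k)+O_N(1)$, where the first constant is absolute. For tameness use repeatedly the estimate
\[
\int\frac{\lo\,|z-p|\,d^2t}{|t-p||t-z||t-\alpha|}=O\Big(\lo\,\min\Big(1,\frac{|z-p|}{|\alpha-p|}\Big)\Big).
\]
It gives the bound $O(\lo\min(1,|z-p|/|1-p|))$ for $f$, and then $O(\lo)$ for $g$ and $\varphi_v$.

Expand $L_{w(a)}(p,z)\prod_\zeta(\zeta-p)/(a_\zeta-p)$ in powers of $\xi=z-p$, and replace each $(a_\zeta-p)^{-j}$ by $\partial_p^{j-1}C_\zeta/(j-1)!$. Call the result $f^0(p,\bar p,z)$. By Cauchy's estimates it converges for $|\xi|<\ve/4$, provided the $C_\zeta(\cdot,\bar p)$ are holomorphic in the disc of radius $\ve$ about $p$ and this disc avoids $0,1$.

\begin{lem}\label{top}
For generic $p$ and small $\xi$ of generic argument, $g$ is a polynomial of degree $\le J+1$ in $\log|\xi|^2$ whose coefficients are convergent Laurent series in $|\xi|$. The coefficient of $\log^{J+1}|\xi|^2$ is $f^0/(J+1)$.
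\end{lem}
\begin{proof}
Write $\xi=\varrho e^{i\vartheta}$. Away from finitely many directions, $f$ and $g$ have convergent expansions in $\varrho$ and $\log\varrho$, of degree $\le J$ in $\log\varrho$ in the case of $f$. By lemma \ref{anal} both are holomorphic in a strip about the real $\vartheta$-axis. Cauchy's formula on two generic horizontal lines in this strip shows that the expansions are uniform in $\vartheta$. We may thus expand in the functions $\xi^m|\xi|^{2b}\log^j|\xi|^2$.

We claim that the terms of $f$ with $b=0$ contain no logarithms and add up to $f^0$. Granting this, note that $(\bar\xi\partial_{\bar\xi})^{J+1}g=J!\,f$. The operator $\bar\xi\partial_{\bar\xi}$ preserves the degree in the logarithm if $b\ne0$, and lowers it by one if $b=0$. The lemma follows.

To prove the claim, take a radial cutoff $\chi$ equal to $1$ near $0$ and put
\[
M(s)=\int\chi\,f\,\xi^{-m}|\xi|^{2s-2}\,d^2\xi .
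\]
The terms in question are given by the polar part of $M$ at $s=0$. Multiply each $b_\zeta$ by $(|a_\zeta-p|^2/(1+|a_\zeta-p|^2))^{s_\zeta}$, with new parameters $s_\zeta$. Insert \eqref{sv}, where $j=|v|+2$. We compute on the normal crossing compactification of the configurations of $z,t_i,a_\zeta$ in $\mathbb P^1$, with $p,0,1,\infty$ fixed. The antiholomorphic factor of the integrand is the conjugate of
\[
\beta=\frac{d\xi\wedge\bigwedge dt_i\wedge\bigwedge da_\zeta}{(t_1-p)(t_2-t_1)\cdots(z-t_j)}.
\]
The components of $\xi=0$ are the divisors where $z$ and some set of the $t_i$ and $a_\zeta$ tend to $p$. Counting powers, $\beta$ has a simple pole along the divisor $D_0$ where this set consists of all the $t_i$ and no $a_\zeta$. It has no pole along the other components.

The $b_\zeta$ are smooth near $p$, and the integrand is integrable, with room to spare, across the boundary divisors not contained in $\xi=0$. On $\C$ the distribution $|x|^{2s}x^{-e}$ is holomorphic for $\operatorname{Re}s>-1$. The distribution $|x|^{2s}x^{-e}\bar x^{-1}$ has there at most a simple pole, at $s=0$. The parameters $s_\zeta$ do not occur in the exponent along $D_0$. Hence $sM$ is holomorphic when $s$ and the $s_\zeta$ have real parts $>-\ve$. In particular there are no logarithms.

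When the $\operatorname{Re}s_\zeta$ are large, the residue at $s=0$ is computed by Taylor expansion of $\sL_{w(a)}$ under the integral over the $a_\zeta$. The coefficient of $\xi^m\bar\xi^0$ in $\sL_{w(a)}$ is that of $\xi^m$ in $L_{w(a)}$. The regularized integral of $b_\zeta(a)(a-p)^{-e}d^2a/\pi$, continued to $s_\zeta=0$, is $\partial_p^{e-1}C_\zeta/(e-1)!$. This proves the claim.
\end{proof}

Put $\theta_v=L_v(0,1)$, taken along the unit interval. Loops in the space of complex $(p,\bar p,z,\bar z,q,\bar q)$ act on functions by analytic continuation.

\begin{prop}\label{ext}
There is an operator $\Xi=\Xi'(\gamma-1)^{J+1}(\gamma_0-1)$, where $\gamma_0,\gamma$ are loops and $\Xi'$ is a linear combination of loops, such that
\[
\Xi\varphi_v=c_k\theta_v\qquad(|v|\le2k),
\]
with $c_k\neq0$. The data $\gamma_0,\gamma,\Xi'$ do not depend on $k$. All the loops can be taken arbitrarily close to finitely many fixed paths along which $p,z,q$ are actual points of $\C-\{0,1\}$, possibly coinciding with each other.
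\end{prop}
\begin{proof}
Start with $p$ generic and $|p-q|\ll|z-p|\ll1$. Near $p=q$,
\[
\varphi_v=-g(p,\bar q;z,\bar z)\log|p-q|^2+(\text{a real analytic function}).
\]
Indeed, $g(t,\bar t;z,\bar z)\,p/t$ differs from its value at $(t,\bar t)=(p,\bar q)$ by analytic multiples of $t-p$ and $\bar t-\bar q$, and these contribute analytic Cauchy transforms. Let $\gamma_0$ take $\bar p$ once around $\bar q$. Then $\gamma_0-1$ turns $\varphi_v$ into a multiple of $g(p,\bar q;z,\bar z)$.

Let $\gamma$ multiply $z-p,\ \bar z-\bar p,\ q-p,\ \bar q-\bar p$ by $e^{i\tau}$, $0\le\tau\le2\pi$. By lemma \ref{top}, $(\gamma-1)^{J+1}$ now produces a nonzero multiple of $f^0(p,\bar q,z)$.

This function is holomorphic in $p,z$ and antiholomorphic in $q$. So any loop in the variables $(p,\bar q)$ is realized by moving the actual points $p$ and $q$, with $z-p$ kept small and fixed. A polylogarithm with trivial monodromy on the finite cover has logarithmic growth, and is therefore constant. By unipotence we can choose loops $\gamma_1,\dots,\gamma_j$ on that cover, and integers $e_i\ge1$, as follows. Each $e_i$ is the largest exponent such that
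\[
\Phi_i=(\gamma_i-1)^{e_i}\Phi_{i-1}\ne0\qquad(\Phi_0\text{ being here }\Phi),
\]
and $\Phi_j$ is a constant.

If $(\gamma_i-1)^{e+1}$ kills each of $K$ functions, then $(\gamma_i-1)^{Ke}$ sends their product to $(Ke)!/e!^K$ times the product of their images under $(\gamma_i-1)^e$. Each term of $f^0$ is a rational function times one derivative of each $C_\zeta$. Applying the $(\gamma_i-1)^{Ke_i}$ in turn thus replaces every $C_\zeta$, up to a common nonzero factor, by $1/(\zeta-p)$; see \eqref{cau}. This amounts to putting $a_\zeta=\zeta$, and we obtain a multiple of $L_{0v1}(p,z)$.

Finally take the variation as $p$ goes around $0$, and then as $z$ goes around $1$, approaching along the unit interval. The letters $0,1$ do not occur in $v$. By the composition formula for iterated integrals, the result is $\pm(2\pi i)^2L_v(0,1)$.
\end{proof}

\section{Iterated Integrals on the Interval}\label{S6}
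Put $Q=1+x+\dots+x^K$. The forms $x^jdx/Q$, $0\le j<K$, have the same $\F$-span as the $dx/(x-\zeta)$. From now on $v$ is a word in these $K$ rational forms. We extend $\varphi_v$ and $\theta_v$ by linearity, and write $L_v(x)$ for the iterated integral from $0$ to $x$. The $\theta_v$ are real, $\theta_\emptyset=1$, and proposition \ref{ext} still holds.

\begin{prop}\label{dense}
Put $\kappa=K^{k/3}$. Let $k$ be large, and let $H$ be large in terms of $k$. There are at least $H^{\kappa/2}$ integer vectors $(m_v)_{|v|\le2k}$ with $|m_v|\le H^2$ whose values $\sum m_v\theta_v$ differ pairwise by at least $H^{-\kappa}$.
\end{prop}

The $L_v$ are linearly independent over $\C(x)$ (see \cite{Br3,VZ}). Put $\sH_j=\bigoplus_{|v|\le j}\Q[x]L_v$. Integrating by parts, every $F\in\sH_{2k}+Q^{-1}\sH_{2k-1}$ has a primitive $\sum P_vL_v\in\sH_{2k}$. For a vector $t=(t_v)_{|v|\le2k}$ put
\[
\langle F\rangle_t=\sum P_v(1)t_v-P_\emptyset(0)t_\emptyset .
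\]
Then $\langle F\rangle_\theta=\int_0^1F$. Let $R\ge K^k$ be the number of words of length $\le k$. Let $M(t)$ be the matrix with entries $\langle x^{a+a'}L_vL_{v'}\rangle_t$. Its rows are indexed by $|v|\le k$, $0\le a<n$, and its columns by $|v'|\le k$, $0\le a'<2n$.

\begin{lem}\label{zero}
If $t_\emptyset\ne0$ and $n>4(K+2)R$, then $M(t)$ has rank $Rn$.
\end{lem}
\begin{proof}
Let $L$ be the column of the $L_v$ with $|v|\le k$, so that $L'=AL$ for a rational matrix $A$. Put $S(y)=\langle LL^T/(y-x)\rangle_t$, a formal series in $1/y$. Integration by parts in $x$ gives
\[
S'=AS+SA^T+A_1,
\]
where $A_1$ is rational. Both $A$ and $A_1$ are $O(1/y)$ and have denominator $y(y-1)Q(y)$.

On pairs of row vectors over $\C(y)$ define
\[
r(P,U)=PS-U,\qquad\nabla(P,U)=(P'+PA,\ U'-UA^T-PA_1).
\]
Then $r(\nabla e)=r(e)'-r(e)A^T$. The first factor is the differential module spanned by the $L_v$, and the second is its dual. Every nonzero submodule of the first factor contains a horizontal vector, by unipotence. By the independence of the $L_v$, it therefore contains the vector $P_\emptyset$ which represents $L_\emptyset=1$.

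Suppose the rows of $M(t)$ are dependent. This gives $e=(P,U)$ with $P\ne0$, with $P$ and $U$ polynomial of degree $<n$, and with $r(e)=O(y^{-2n-1})$. Let $\mathcal M$ be the differential module generated by $e$, and let $\mu\le2R$ be its dimension.

We claim that $\mathcal M$ contains the second factor. If not, the annihilator of its intersection with the second factor contains $P_\emptyset$. So the $\emptyset$-component of $U$ vanishes on that intersection. Also $\mathcal M$ contains some $e_1=(P_\emptyset,U_1)$, and $\nabla e_1$ lies in the intersection. Hence the $\emptyset$-component of $r(e_1)$ has derivative zero. This is absurd, since $S_{\emptyset\emptyset}=t_\emptyset\log(y/(y-1))$ is not rational.

Choose $\mu-R$ coordinates of $P$ which are independent on $\mathcal M$. Form the determinant of these coordinates and the $R$ coordinates of $U$, evaluated on $e,\nabla e,\dots,\nabla^{\mu-1}e$. It is a nonzero rational function with denominator $(y(y-1)Q)^{\mu^2}$, so its degree is at least $-4(K+2)R^2$. On $\mathcal M$ the other coordinates of $P$ are linear combinations of the chosen ones. So we may replace $-U$ by $r$ without changing the determinant. Its degree is then at most $(\mu-R)n-2Rn\le-Rn$, a contradiction.
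\end{proof}

\begin{proof}[Proof of proposition \ref{dense}]
We show that no nonzero integer vector $t$ satisfies
\begin{equation}\label{body}
|t_\emptyset|\le H^\kappa,\qquad|t_v-t_\emptyset\theta_v|\le1/H .
\end{equation}
Such a $t$ would have $t_\emptyset\ne0$. Put $h=20(k+1)$ and $n=\lfloor(\log H)/2h\rfloor$. Forming the primitives above does not raise degrees beyond $3n$. So $D=\operatorname{lcm}(1,\dots,3n)^{2k+1}$ clears all denominators, and the linear map $t\mapsto DM(t)$ has norm $\le e^{hn}$. The integer matrix $DM(t)$ is therefore within $e^{-hn}$ of $Dt_\emptyset M(\theta)$.

The $L_v$ are holomorphic in a fixed neighbourhood of $[0,1]$. By polynomial approximation, the $j$-th singular value of $M(\theta)$ is at most $e^{Cn-cj}$, where $c,C$ depend only on $N$. So all but $O(\kappa hn)$ of the $Rn$ singular values of $DM(t)$ are at most $2e^{-hn}$, and the rest are $e^{O(\kappa hn)}$. By lemma \ref{zero} their product is at least $1$. Hence $R=O(\kappa^2h)$, which is false for large $k$.

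By Mahler's theorem on polar bodies \cite[Ch.~VIII]{Ca}, the successive minima of the polar of \eqref{body} are bounded in terms of $k$. Its covering radius is therefore bounded too. This means that every $x\in[0,1]$ is within $O_k(H^{-\kappa})$ of some $\sum m_v\theta_v$ with $m_v=O_k(H)$. The proposition follows.
\end{proof}

\section{The Main Theorem}
Take the terminals $0,1$ and $36$ further points $p_i,z_i,q_i$, $i\in\Z/12$. Their configuration space has real dimension $r=72$. Number the $s=144=2r$ triples $(p_i,z_j,q_{i+j})$ in any order. Two different triples have at most one point in common. Write $\varphi^{(i)}_v$ for $\varphi_v$ evaluated on the $i$-th triple.

In what follows $C_0$ denotes absolute constants, while $c,C>0$ may depend on $N$ but not on $k$ or $n$. We take $k$ large, and then $n$ large in terms of $k$. Factors depending only on $k$ and $N$ are thus absorbed in $e^{Cn}$.

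The $r$ phases $x/\bar x$ and $(x-1)/(\bar x-1)$ of the $36$ points are local coordinates off the real axis. For $0\le i\le s$, let $\sF_i$ be the space of formal complex linear combinations of the functions
\[
\Pi\cdot\varphi^{(1)}_{v_1}\cdots\varphi^{(i)}_{v_i},\qquad|v_j|\le2k,
\]
where $\Pi$ is a monomial in the phases with exponents in $[0,n)$. Write $|F|$ for the sum of the absolute values of the coefficients of $F$. Call $F$ {\it integral} if they are integers. Let $\Xi_i:\sF_i\to\sF_{i-1}$ be the linear map which replaces $\varphi_v^{(i)}$ by $\theta_v$.

By section \ref{S5} there are letters and cells, independent of $k$, on which all these functions lie in $\sE_\ell$ with $\ell\le C_0k$. Let $\sU$ be the complement of the letters in a finite cover of the complex torus. Choose a nonzero integer polynomial $\Delta$ in the points and their conjugates which vanishes wherever a letter does. Put $W=W_0^m|\Delta|^2$, with $m$ so large that $W\to0$ as $\delta\to0$. We are free to increase $m$, to replace $W$ by a power, and to scale it to have integer coefficients, all independently of $k$. Put
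\[
\|F\|^2=\pi^{-36}\int W^n|F(x)|^2\prod d^2x .
\]

\begin{lem}\label{hold}
There is $\eta=c\,C_0^{-k}\le1$ such that for all $F\in\sF_i$ with $|F|\le1$:\newline
(i) $\|F\|\le e^{Cn}$. For $\lambda\ge Cn$, $F$ is within $e^{-\lambda}$ of a subspace of $L^2(W^n)$, independent of $F$, of dimension at most $Ck^r\lambda^r$.\newline
(ii) $\|\Xi_iF\|\le e^{Cn}\|F\|^\eta$ if $i\ge1$.
\end{lem}
\begin{proof}
Compactify $\sU$ with normal crossing boundary. The closures of the cells are covered by finitely many polydiscs $|y_j|<e^{-2}$ in charts defined for $|y_j|<1$. Suppose the boundary in such a chart is $y_1\cdots y_a=0$. On each component of the intersection of a cell with the polydisc,
\begin{equation}\label{loc}
F=(y_1\cdots y_a)^{-Cn}\sum_{0\le j_1,\dots,j_a\le\ell}F_j(y)\prod\log^{j_b}y_b,
\end{equation}
with the $F_j$ holomorphic and bounded by $e^{Cn}$ for $|y_b|\le e^{-1/2}$.

The cells are semialgebraic, so there are finitely many components, and the $\arg y_b$ are bounded on them. The function $W$ tends to $0$ at the boundary. By the \L ojasiewicz inequality, after replacing $W$ by a power, $W^{n/2}$ absorbs the poles and logarithms in \eqref{loc}. Thus $\|F\|$ is at most $e^{Cn}$ times the largest value of the $|F_j|$ on the small polydiscs. Truncating the $F_j$ at degree $C\lambda$ gives (i).

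For (ii) we use the two-constants theorem in two forms. First, $F$ is bounded by $e^{Cn}$ near any fixed path in $\sU$. So a bound $\ve\le1$ on a fixed ball at one end gives a bound $e^{Cn}\ve^c$ at the other. The same holds if the initial bound is an $L^2$ bound on a real ball. Second, suppose a coordinate $y$ ranges over an annulus of fixed modulus in $\sU$. Then $F$ is holomorphic on a strip in $\log y$, and going $j$ times around the annulus costs an exponent $C_0^{-j}$, where $C_0$ is absolute.

Apply proposition \ref{ext} to the $i$-th triple. Place the other terminals generically, away from the paths, and perturb the loops into $\sU$. Each $\varphi^{(j)}$ with $j<i$ involves at most one of the three moving points. By lemma \ref{anal} it is holomorphic and single-valued along the loops, and so are the phases. Hence $\Xi F=c_k\Xi_iF$. The loop $\gamma$ goes around the parameter dilating the triple, and it is traversed at most $J+1\le C_0k$ times. All other paths are fixed. So $\Xi_iF$ is bounded on a fixed ball by $e^{Cn}\|F\|^{cC_0^{-k}}$.

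It remains to pass from a ball to the norm. By lemma \ref{anal} the branches of $\Xi_iF$ on the different cells are continuations of one another along fixed paths. So smallness propagates to a ball in each of the components above. Going at most $\ell+1$ times around each $y_b$, and solving \eqref{loc} for $\Xi_iF$ by finite differences, we bound its coefficients $F_j$ on the torus $|y_b|=e^{-1}$. This costs a further exponent $cC_0^{-k}$. The maximum principle completes the proof.
\end{proof}

By proposition \ref{red}, for $m$ large enough, $\|F\|^2\in\F\cdot\sP^4_E$ for all integral $F$, where $E\le C_0k$. We may assume $\sP_E^4$ has finite dimension, and we put
\[
d=[\F:\Q]\dim_\Q\sP^4_E .
\]
Apply lemma \ref{int}(ii) on each cell, and intersect the resulting group with $\F\cdot\sP_E^4$. We get $h\le Ck^C$, integers $D_n$, and a subgroup of rank $\le d$ in a fixed lattice. It contains $D_n\|F\|^2$ for all integral $F$, and this element has coordinates at most $|F|^2e^{hn}$. Increase $h$ so that it exceeds the constants $C$ of lemma \ref{hold}, and put $H=\lceil e^{hn}\rceil$.

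\begin{lem}\label{pack}
Let $\mathcal A$ be a set of integral elements of $\sF_i$ with $|F|\le H^{3s}$, at mutual distances $\ge10\ve$. Suppose they all lie within $\ve$ of a subspace of dimension $\rho$. Then $\log\#\mathcal A\le C_0\,d\rho\log H$.
\end{lem}
\begin{proof}
Suppose $a_1>\dots>a_j$ are nonzero squared distances in $\mathcal A$ with $a_{b+1}<a_b/2H$. The $H^j$ sums $\sum m_bD_na_b$ with $0\le m_b<H$ are distinct. They lie in a group of rank $\le d$ and have coordinates at most $jH^{6s+3}$. For large $H$ this rules out $j=(6s+4)d$. So the nonzero distances in $\mathcal A$ lie in at most $(6s+4)d$ intervals of the form $[a,a\sqrt{2H}]$.

Consider a subset whose diameter lies in such an interval. Project it to the subspace and cover the image by balls of radius $\max(a,10\ve)/4$. This splits it into at most $(C_0H)^{2\rho}$ subsets of diameter less than $\max(a,10\ve)$. Each of these is a point or has its diameter in a lower interval. Repeating this through the intervals proves the lemma.
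\end{proof}

\begin{thm}\label{main4}
$\lim_{E\to\infty}(\dim_\Q\sP^4_E)^{1/E}=\infty$.
\end{thm}
\begin{proof}
Call $F_1,\dots,F_\rho$ a {\it $\lambda$-chain} if each $F_b$ is at distance $\ge e^{-\lambda}$ from the complex span of its predecessors. We claim that $\sF_i$ contains a $\lambda_i$-chain of $\rho_i$ integral elements with $|F_b|\le H^{3i}$, where
\begin{equation}\label{ind}
\rho_i\ge\Big(\frac{\kappa}{C_0d}\Big)^in^r,\qquad\lambda_i=\Big(\frac C\eta\Big)^{i}\kappa hn .
\end{equation}
For $i=0$ take the $n^r$ monomials in the phases. A polynomial of degree $<n$ in each phase with one coefficient equal to $1$ has $L^2$ norm at least $e^{-Cn}$ on a fixed box, by the Remez inequality.

Given the chain $F_1,\dots,F_\rho$ for $i-1$, let $\mathcal A$ be the set of all sums
\[
\sum_{b=1}^\rho\Big(\sum_vm_{b,v}\varphi_v^{(i)}\Big)F_b,
\]
where each $(m_{b,v})_v$ is one of the vectors of proposition \ref{dense}. Since $\rho\le\dim\sF_{i-1}=O_{k,N}(n^r)$, these sums have $|F|\le H^{3i}$. Their number is at least $H^{\kappa\rho/2}$.

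Let $F$ be the difference of two of them. Then $\Xi_iF=\sum c_bF_b$, where the $c_b$ are not all zero and the nonzero ones are at least $H^{-\kappa}$ in absolute value. Looking at the last nonzero $c_b$ gives $\|\Xi_iF\|\ge H^{-\kappa}e^{-\lambda_{i-1}}$. Lemma \ref{hold}(ii), applied to $F/2H^{3s}$, gives $\|F\|\ge10e^{-\lambda_i}$ if the constant $C$ in \eqref{ind} is large enough.

Choose a maximal $\lambda_i$-chain in $\mathcal A$, of length $\rho_i$. All of $\mathcal A$ lies within $e^{-\lambda_i}$ of its span. Lemma \ref{pack} gives $\kappa\rho/2\le C_0d\rho_i$, which proves the claim.

Now take $i=s$ and $\lambda=\lambda_s$. The elements of the chain have norm at most $e^\lambda$. By lemma \ref{hold}(i) they lie within $e^{-4\lambda}$ of a subspace of dimension $\rho'\le Ck^r\lambda^r$. The volume they span is at least $e^{-\lambda\rho_s}$. If $\rho_s>2\rho'$, that volume is also at most $(2\sqrt{\rho_s})^{\rho_s}e^{\lambda\rho'-4\lambda(\rho_s-\rho')}$, which is smaller. So $\rho_s\le2\rho'$, and \eqref{ind} gives
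\[
\Big(\frac\kappa{C_0d}\Big)^{2r}\le Ck^r\Big(\Big(\frac C\eta\Big)^s\kappa h\Big)^r .
\]
Since $\kappa=K^{k/3}$, $h\le Ck^C$ and $\eta=cC_0^{-k}$, we obtain
\[
d\ge c\,k^{-C}\,C_0^{-k}\,K^{k/6}.
\]
This holds for all large $k$, with $E\le C_0k$. Therefore
\[
\liminf_{E\to\infty}(\dim_\Q\sP^4_E)^{1/E}\ge(K^{1/6}/C_0)^{1/C_0}.
\]
The constant $C_0$ is absolute and $K=N-1$ is arbitrary, so the theorem follows.
\end{proof}

Theorem \ref{main} now follows from lemma \ref{incl}(i).

\end{document}
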